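\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fl}[1]{\lfloor#1\rfloor}

\begin{document}

\title[A binary Goldbach theorem for fractional powers]{A binary Goldbach theorem for almost every fractional power close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the binary Goldbach problem for fractional powers, with no exceptional set of large $N$, for almost every exponent close to $1$. Let $p$ and $q$ denote primes.

\begin{thm*}
For almost every $c\in(1,60/59)$ the following hold.

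\emph{(i)} For every $\eps>0$, the inequality $|p^c+q^c-N|<\eps$ is solvable for all sufficiently large real $N$.

\emph{(ii)} Every sufficiently large integer has the form $\fl{p^c}+\fl{q^c}$.
\end{thm*}

\noindent The proof rests on a maximal estimate for the curves $x^c+y^c=\nu$. This estimate also shows that $\{x^c+y^c:x\in E_1,\ y\in E_2\}$ contains an interval for almost every $c>0$, whenever $E_1,E_2\subset(0,\infty)$ are Borel sets whose Hausdorff dimensions add up to more than $79/40$.
\end{abstract}
\maketitle

\section{Introduction}

Additive problems in non-integer powers of primes go back to a 1952 paper of Piatetski-Shapiro \cite{PiS}.

The letters $p,q,p_i$ always stand for primes, and $\dim_H$ is Hausdorff dimension. For non-integer $c>1$, let $H(c)$ be the least $r$ such that, for every $\eps>0$, the inequality
$$|p_1^c+\dots+p_r^c-N|<\eps$$
is solvable for all sufficiently large real $N$. Clearly $H(c)\geq2$. Piatetski-Shapiro proved that $H(c)$ is finite, and that $H(c)\leq5$ for $c<3/2$. Near $c=1$ the basic results parallel those on Goldbach's problem:

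\begin{thm*}[Tolev, Laporta]
Let $1<c<15/14$. Then:

\emph{(i)} $H(c)\leq3$.

\emph{(ii)} For every $\eps>0$, the set of $N\in[0,T]$ for which $|p^c+q^c-N|<\eps$ has no solution has measure $o(T)$.
\end{thm*}

Part (i) is from \cite{Tolev} and part (ii) from \cite{Laporta1}. Both ranges have since been enlarged several times; see \cite{KL,Baker1} and the references there.

The companion equation
\begin{equation}\label{eq:floor}
\fl{m^c}+\fl{n^c}=N
\end{equation}
has a similar history. It is solvable in integers, for all large $N$, when $c<4/3$ (Deshouillers \cite{Desh}) and indeed when $c<3/2$ (Konyagin \cite{Kon}). Kumchev \cite{Kum} showed that $m$ can be taken prime when $c<16/15$. Petrov and Tolev \cite{PT} showed that in addition $n$ can be taken to be an almost prime when $c<29/28$. With two primes, Laporta \cite{Laporta2} solved \eqref{eq:floor} for almost all $N$ when $c<17/16$, and Baker \cite{Baker2} has studied the size of the exceptional set. The mixed equation $\fl{p^c}+q=N$ is treated in \cite{GGL}, for $c<13/15$ and on average over $c$.

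Our concern is to remove the exceptional set of $N$ from the two binary problems. Kumchev \cite{Kum} describes this, for \eqref{eq:floor}, as possibly at least as difficult as the binary Goldbach problem. To our knowledge it had not been shown for either problem that even one exponent $c>1$ has no large exceptions. Averaging over $c$ does not by itself help. The expected number of representations of $N$ is roughly $N^{2/c-1}$, so a second moment argument can at best bound the measure of the bad exponents for a given $N$ by $N^{1-2/c}$, and these bounds are not summable. We prove:

\begin{thm}\label{thm:primes}
For almost every $c\in(1,60/59)$ the following hold.

\emph{(i)} If $0\leq\tau<\frac{60}{59c}-1$, then for all sufficiently large real $N$ the inequality
$$|p^c+q^c-N|<N^{-\tau}$$
has $\gg N^{2/c-1-\tau}(\log N)^{-2}$ solutions. In particular $H(c)=2$.

\emph{(ii)} Every sufficiently large integer has the form $\fl{p^c}+\fl{q^c}$.

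\noindent Moreover, for $1<c_1<60/59$, the set of $c\in(1,c_1]$ for which $H(c)\neq2$ or \emph{(ii)} fails has Hausdorff dimension at most $\frac12+30(1-1/c_1)$.
\end{thm}

The only fact about primes that we use is the prime number theorem with its classical error term. The rest is a statement about the images of cartesian products under the maps $(x,y)\mapsto x^c+y^c$, and it applies equally to fractal sets. For real-valued maps, the general criterion of Peres and Schlag \cite{PeS} gives interior points in typical images of sets of dimension greater than $2$, which says nothing in the plane. For products and this family of maps we get below that threshold:

\begin{thm}\label{thm:fractal}
Let $E_1,E_2\subset(0,\infty)$ be Borel sets with $\dim_HE_1+\dim_HE_2>79/40$. Then $\{x^c+y^c:x\in E_1,\ y\in E_2\}$ contains an interval for almost every $c>0$.
\end{thm}

The proof views the curves $x^c+y^c=\nu$ as graphs of maps, and composes two of them by a $TT^*$ argument. The compositions form a family with four independent parameters. Two of these are averaged over, and this is enough for decoupling to give a power saving. That the absence of a group structure should produce such a saving is the theme of Christ's trilinear inequalities \cite{Christ}. The non-degeneracy we use is a multi-parameter cinematic curvature condition, as in \cite{CGY,Zahl}. High frequency decay under conditions of this kind was obtained from decoupling by Lee, Lee and Oh \cite{LLO} and by Chen, Guo and Yang \cite{CGY}, and Lemma \ref{lem:count} below is a variant of their estimates. Its proof uses the small-step iteration of Pramanik and Seeger \cite{PrS}, and it descends through moment curves of decreasing degree as in \cite{BGHS,GGW}.

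Our method gives no individual exponent. One expects $H(c)=2$ for every $c\in(1,2)$, and this remains open.

\section{Statement of the main results}

We write $e(t)=e^{2\pi it}$. The \emph{spectrum} of a function is the support of its distributional Fourier transform. A bounded function $f$ on $\R$ has \emph{frequency $R$} if its spectrum lies in $\{R/2\leq|\xi|\leq2R\}$. In that case $\|f^{(n)}\|_\infty\ll_nR^n\|f\|_\infty$, by Bernstein's inequality.

Fix a real even Schwartz function $\varphi$ with $\widehat\varphi=1$ on $[-1,1]$ and $\supp\widehat\varphi\subset[-2,2]$. For a finite measure $\mu$ let $S_j\mu=\mu*2^j\varphi(2^j\cdot)$. Then $S_j\mu-S_{j-1}\mu$ has frequency $2^j$.

A nonzero compactly supported measure $\sigma$ on $\R$ is \emph{$s$-Frostman} if $\sigma(I)\ll|I|^s$ for all intervals $I$. Every Borel set of dimension greater than $s$ contains the support of such a measure (see \cite{Mattila}, Theorem 8.8).

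\begin{defn}\label{def:B}
Let $L_0>1$ be the root of $L=1+e^{-L}$, and put
$$\mathcal A=\{(x,y,c)\in(0,\infty)^3:\ c\,|\log(y/x)|\notin\{0,L_0\}\}.$$
Let $\gamma_{c,\nu}(y)=(\nu-y^c)^{1/c}$, which is an involution of $(0,\nu^{1/c})$. Given $\chi\in C_c^\infty(\mathcal A)$ and continuous functions $f,g$, define
$$B_{c,\nu}(f,g)=\int f(\gamma_{c,\nu}(y))\,g(y)\,h_{c,\nu}(y)\,dy,\qquad
h_{c,\nu}(y)=\frac{\chi(\gamma_{c,\nu}(y),y,c)}{c\,\gamma_{c,\nu}(y)^{c-1}},$$
with $h_{c,\nu}(y)=0$ where $\gamma_{c,\nu}(y)$ is not defined.
\end{defn}

The function $B_{c,\nu}(f,g)$ is continuous in $(c,\nu)$. As a function of $\nu$, it is the density of the image of $f(x)g(y)\chi(x,y,c)\,dx\,dy$ under $(x,y)\mapsto x^c+y^c$. In particular, exchanging $f$ and $g$ amounts to exchanging the first two variables of $\chi$, and this preserves $\mathcal A$. Both theorems of the introduction come from the next one.

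\begin{thm}\label{thm:key}
Let $\chi\in C_c^\infty(\mathcal A)$, let $\sigma$ be $s$-Frostman with $1/2<s\leq1$, and let $0<\kappa<(2s-1)/40$. If $f$ has frequency $R\geq1$ and $g\in L^2(\R)$ is continuous, then
$$\int\sup_\nu|B_{c,\nu}(f,g)|\,d\sigma(c)\leq CR^{-\kappa}\|f\|_\infty\|g\|_2,$$
where $C$ depends only on $\chi$, $\sigma$, $s$ and $\kappa$.
\end{thm}

\begin{rem}
There is no such decay for the linear family $x-cy=\nu$. The product of $x^{iR}$ and $y^{-iR}$ is constant on every line $x=cy$.
\end{rem}

Theorem \ref{thm:key} depends on two lemmas. For a smooth function $\Gamma(x,a)$ of $x\in\R$ and $a\in\R^n$, let
$$W_\Gamma=\det\big(\partial_x^{\,i-1}\partial_{a_j}\Gamma\big)_{1\leq i,j\leq n}$$
be the Wronskian in $x$ of its derivatives with respect to the parameters. For $\zeta=(c,\nu,u,v)$ put
$$G(x,\zeta)=\gamma_{c+u,\nu+v}\big(\gamma_{c,\nu}(x)\big).$$

\begin{lem}[Curvature Lemma]\label{lem:curv}
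Let $(x_*,y_*,c_*)\in\mathcal A$ and $\nu_*=x_*^{c_*}+y_*^{c_*}$. There is a closed box $\mathcal N\subset\R^5$, centered at $(x_*,c_*,\nu_*,0,0)$, on which $G$ is smooth and
$$|W_G|+|\partial_xW_G|\gg|u|\,(|u|+|v|).$$
\end{lem}

\begin{lem}[Counting Lemma]\label{lem:count}
Let $C_0,C_1,\ldots$ be positive constants. Let $b\in C_c^\infty(\R\times\R^4)$ be supported in the ball of radius $C_0$ about the origin, and let $\Gamma$ be real and smooth on the $C_0^{-1}$-neighborhood of $\supp b$. Suppose that the derivatives of $b$ and $\Gamma$ of order $n\geq0$ are bounded by $C_n$, and that
$$|W_\Gamma|+|\partial_xW_\Gamma|\geq C_0^{-1}\quad\text{on }\supp b.$$
Let $F$ be a Borel function on $\R^2$ with $|F|\leq1$, such that every $F(x,\cdot)$ has frequency $R\geq1$, and put
$$\Phi(a)=\int F(x,\Gamma(x,a))\,b(x,a)\,dx.$$
Then, for every $\eps>0$,
$$\sum_Q\sup_Q|\Phi|^{20}\ll R^{1+\eps},$$
where $Q$ runs over a grid of cubes of side $1/R$ in $\R^4$. The implied constant depends only on $\eps$ and the $C_n$.
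\end{lem}

We shall use Theorem \ref{thm:key} in the following form. Let $\mu_1,\mu_2$ be positive measures of mass $O(1)$, let $j\geq1$, and let $M_i=\|S_j\mu_i\|_\infty+\|S_{j-1}\mu_i\|_\infty$. Then
\begin{multline}\label{eq:step}
\int\sup_\nu\big|B_{c,\nu}(S_j\mu_1,S_j\mu_2)-B_{c,\nu}(S_{j-1}\mu_1,S_{j-1}\mu_2)\big|\,d\sigma(c)\\
\ll2^{-\kappa j}\big(M_1M_2^{1/2}+M_1^{1/2}M_2\big).
\end{multline}
Indeed, the difference equals
$$B_{c,\nu}(S_j\mu_1-S_{j-1}\mu_1,\,S_j\mu_2)+B_{c,\nu}(S_{j-1}\mu_1,\,S_j\mu_2-S_{j-1}\mu_2),$$
and $\|S_j\mu_i\|_2^2\leq\|S_j\mu_i\|_1\|S_j\mu_i\|_\infty\ll\|S_j\mu_i\|_\infty$.

\begin{proof}[Proof of Theorem \ref{thm:primes}]
Fix a smooth $\chi\geq0$ with compact support in
$$\{1<x<y<2x<9,\ 0.9<c<1.1\}\subset\mathcal A,$$
which is positive at $(t,3t/2,c)$ for all $t\in[2,4]$ and $c\in[1,60/59]$. Fix also a smooth $\phi\geq0$ with integral $1$ and support in $[-1,1]$.

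Let $1<\vartheta<60/59$. Throughout, $X$ is a large power of $2$ and $\delta=X^{-\vartheta}$. Put
$$f_X(x)=\frac1X\sum_{p\leq10X}(\log p)\,\frac1\delta\,\phi\Big(\frac{x-p/X}\delta\Big).$$
Call $c\in(1,\vartheta)$ \emph{$\vartheta$-regular} if
$$\sup_\nu|B_{c,\nu}(f_X,f_X)-B_{c,\nu}(1,1)|\to0\qquad(X\to\infty).$$

\medskip
\emph{Step 1: the $c\in(1,\vartheta)$ that are not $\vartheta$-regular form a set of dimension at most $s_0=\frac12+30(1-1/\vartheta)$.} Note that $s_0<1$. The set in question is Borel. If the assertion fails, it supports an $s$-Frostman measure $\sigma$ with $s_0<s<1$, and we can choose $\kappa$ with
$$\tfrac32(1-1/\vartheta)<\kappa<(2s-1)/40.$$
We have $\|f_X\|_1\ll1$. An interval of length $r$ contains at most $rX+1$ of the points $p/X$, and hence
$$\|S_jf_X\|_\infty\ll\Big(1+\frac{\min(2^j,\delta^{-1})}X\Big)\log X.$$
Take $j_0$ with $2^{j_0}\asymp(\log X)^{4/\kappa}$. Since $S_jf_X\to f_X$ uniformly, summing \eqref{eq:step} over $j>j_0$ gives
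\begin{multline*}
\int\sup_\nu\big|B_{c,\nu}(f_X,f_X)-B_{c,\nu}(S_{j_0}f_X,S_{j_0}f_X)\big|\,d\sigma(c)\\
\ll(\log X)^{3/2}\big(2^{-\kappa j_0}+\delta^\kappa(\delta X)^{-3/2}\big)\ll(\log X)^{-2}.
\end{multline*}
Here we used that $\delta^\kappa(\delta X)^{-3/2}=X^{\frac32(\vartheta-1)-\kappa\vartheta}$ is a negative power of $X$. The bound is summable over powers of $2$, so the integrand tends to $0$ for $\sigma$-almost every $c$.

By the prime number theorem, for every $A$,
$$\frac1X\sum_{p\leq xX}\log p=x+O_A\big((\log X)^{-A}\big)\qquad(0\leq x\leq10).$$
Partial summation gives $S_{j_0}f_X=1+o(1)$ uniformly on $[1,9]$. Thus
$$B_{c,\nu}(S_{j_0}f_X,S_{j_0}f_X)=B_{c,\nu}(1,1)+o(1)$$
uniformly in $c$ and $\nu$. So $\sigma$-almost every $c$ is $\vartheta$-regular, which is a contradiction.

\medskip
\emph{Step 2: the inequality.} Let $c$ be $\vartheta$-regular. From now on constants may depend on $c$ and $\vartheta$. The continuous function $\nu\mapsto B_{c,\nu}(1,1)$ is positive on the interval
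$$I_c=\big(1+(3/2)^c\big)\,[2^c,4^c].$$
Hence $B_{c,\nu}(f_X,f_X)\gg1$ on a fixed neighborhood of $I_c$, for all large $X$.

Given a large real $N$, choose $X$ with $NX^{-c}\in I_c$, so that $X\asymp N^{1/c}$. Let $CX^{c-\vartheta}\leq\eps\leq1$, where $C$ is a large constant. Integrating over $|\nu-NX^{-c}|\leq\frac12\eps X^{-c}$ gives
$$\iint_{|x^c+y^c-NX^{-c}|\leq\frac12\eps X^{-c}}f_X(x)f_X(y)\chi(x,y,c)\,dx\,dy\gg\eps X^{-c}.$$
Each pair $(p,q)$ contributes $O(X^{-2}\log^2X)$ to the left side. It contributes only if $p,q\geq X/2$ and $|p^c+q^c-N|\leq\eps/2+O(\delta X^c)<\eps$. Therefore
\begin{equation}\label{eq:many}
\#\{(p,q):\ p,q\geq X/2,\ |p^c+q^c-N|<\eps\}\gg\frac{\eps X^{2-c}}{\log^2X}.
\end{equation}
This gives the conclusion of (i) for all $0\leq\tau<\vartheta/c-1$.

\medskip
\emph{Step 3: the equation.} Let $c$ be $\vartheta$-regular, let $N$ be a large integer, and put $\eps=(\log N)^{-3}$. Apply \eqref{eq:many} with $N+1-\eps$ in place of $N$. We get $\gg\eps X^{2-c}/\log^2X$ pairs of primes $p,q\geq X/2$ with
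$$N+1-2\eps<p^c+q^c<N+1.$$
If the fractional part of $p^c$ is at most $1-2\eps$, then $N-\fl{p^c}<q^c<N-\fl{p^c}+1$, so that $\fl{p^c}+\fl{q^c}=N$. It is therefore enough to show that the number of the remaining pairs is $O(\eps^2X^{2-c})$.

Let $k(t)=(N+1-t^c)^{1/c}$ and $I=\{t\geq X/2:\ k(t)\geq X/2\}$. On this interval $t\asymp k(t)\asymp X$. For a remaining pair we have $p\in I$ and $0<k(p)-q\ll\eps X^{1-c}$. So $p$ determines $q$, and the point $(p^c,k(p))$ lies modulo $1$ in a fixed box of area $O(\eps^2X^{1-c})$.

By the Erd\H os--Tur\'an--Koksma inequality (\cite{KN}, Chapter 2) with cutoff $Y=\fl{X^{1/20}}$, the number of \emph{integers} $m\in I$ with this property is
\begin{equation}\label{eq:ETK}
\ll\eps^2X^{2-c}+\frac XY+(\log X)^2\max_{0<\max(|h|,|l|)\leq Y}\Big|\sum_{m\in I}e\big(hm^c+lk(m)\big)\Big|.
\end{equation}
The phase $\psi(t)=ht^c+lk(t)$ satisfies
$$\psi''(t)=(c-1)t^{c-2}\big(ch-lw(t)\big),\qquad w=(N+1)k^{1-2c},$$
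where $w\asymp X^{1-c}$ and $w'\asymp X^{-c}$ on $I$. Thus $|\psi''|\ll YX^{c-2}\ll X^{-9/10}$. Also $|\psi''|\gg X^{-5/4}$ outside one interval of length $O(X^{3/4})$. This is clear if $l=0$, and it follows from $w'\asymp X^{-c}$ if $l\neq0$.

Van der Corput's test (\cite{GK}, Theorem 2.2) bounds an exponential sum over an interval of length $O(X)$, on which $\lambda\leq|\psi''|\leq\Lambda$, by $O((X\Lambda+1)\lambda^{-1/2})$. So the sums in \eqref{eq:ETK} are $O(X^{3/4})$. Since $2-c>19/20$, the whole of \eqref{eq:ETK} is $O(\eps^2X^{2-c})$. This proves (ii) for $c$.

\medskip
To conclude, let $\vartheta$ increase to $60/59$ along a sequence. By Step 1, almost every $c\in(1,60/59)$ is $\vartheta$-regular for all terms $\vartheta>c$ of the sequence, and Steps 2 and 3 give (i) and (ii). For the last assertion, let $\vartheta$ decrease to $c_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fractal}]
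Choose $\kappa<1/40$ and $s_i$-Frostman measures $\mu_i$ supported in $E_i$, with $0<s_i<1$ and $s_1+s_2>2-\kappa$. Then $\|S_j\mu_i\|_\infty\ll2^{(1-s_i)j}$.

Fix $c_*>0$. The supports of the $\mu_i$ are infinite, so there are $x_*\in\supp\mu_1$ and $y_*\in\supp\mu_2$ with $(x_*,y_*,c_*)\in\mathcal A$. Take $\chi\geq0$ positive at this point, and let $\sigma$ be Lebesgue measure on a small interval around $c_*$.

The right side of \eqref{eq:step} is summable in $j$. So for almost every $c$ near $c_*$, the continuous functions $\nu\mapsto B_{c,\nu}(S_j\mu_1,S_j\mu_2)$ converge uniformly. Their limit is a density for the image of $\chi(x,y,c)\,d\mu_1(x)\,d\mu_2(y)$ under $x^c+y^c$. This image is a nonzero measure with a continuous density, so its support contains an interval. The support lies in $\{x^c+y^c:x\in E_1,\ y\in E_2\}$, because the $\mu_i$ have compact support in $E_i$. Countably many of the intervals around the points $c_*$ cover $(0,\infty)$.
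\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:key}]
By a partition of unity, we may assume that $\chi$ is supported in a small neighborhood of a point $(x_*,y_*,c_*)\in\mathcal A$. Let $\mathcal N$ be the box of Lemma \ref{lem:curv}, shrunk so that its sides are shorter than $1$. Write $\mathcal N=U\times\mathcal Z$ with $U\subset\R$ and $\mathcal Z\subset\R^4$. Normalize $\|f\|_\infty=1$.

It is enough to bound
$$\int\eta(c)B_{c,\nu(c)}(f,g)\,d\sigma(c)=\int g(y)T(y)\,dy,$$
where $\nu(c)$ and $\eta(c)$ are arbitrary Borel functions with $|\eta|\leq1$, and
$$T(y)=\int\eta(c)f(\gamma_{c,\nu(c)}(y))\,h_{c,\nu(c)}(y)\,d\sigma(c).$$
By the Cauchy--Schwarz inequality, we need to show that
\begin{equation}\label{eq:T}
\|T\|_2^2\ll_\eps R^{-(2s-1)/20+\eps}.
\end{equation}

Expand $\|T\|_2^2$ as an integral over $(c_1,c_2,y)$, and substitute $y=\gamma_{c_1,\nu(c_1)}(x)$. This gives
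$$\|T\|_2^2\leq\int|\mathcal K|\,d\omega,\qquad\mathcal K(\zeta)=\int\overline{f(x)}\,f(G(x,\zeta))\,b(x,\zeta)\,dx.$$
Here $\omega$ is the image of $\sigma\times\sigma$ under
$$(c_1,c_2)\mapsto\zeta=\big(c_1,\ \nu(c_1),\ c_2-c_1,\ \nu(c_2)-\nu(c_1)\big),$$
and
$$b(x,\zeta)=\overline{h_{c,\nu}(\gamma_{c,\nu}(x))}\;h_{c+u,\nu+v}(\gamma_{c,\nu}(x))\,|\gamma_{c,\nu}'(x)|.$$
The function $b$ is smooth and depends only on $\chi$. It has compact support in the interior of $\mathcal N$ if $\supp\chi$ is small enough.

We have $\mathcal K=O(1)$, so the set $\{|u|\leq1/R\}$ contributes $O(R^{-s})$, which is acceptable. The rest of $\mathcal Z$ is covered by the $O(\log^2(2R))$ regions
$$\mathcal R=\{\zeta\in\mathcal Z:\ \alpha/2<|u|\leq\alpha,\ \ \beta/2<\max(|u|,|v|)\leq\beta\},$$
where $\alpha,\beta$ are powers of $2$ with $1/R\leq\alpha\leq\beta\leq1$.

Fix such a region. Cut it into $O((\beta/\alpha)^2)$ pieces, by confining $c$ to an interval of length $\alpha/\beta$ and $v$ to an interval of length $\alpha$. Fix a nonempty piece $\mathcal P$ and a point $\zeta_0\in\mathcal P$. For $a\in\R^4$ put
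$$\zeta(a)=\zeta_0+\Big(\frac\alpha\beta a_1,\ a_2,\ \alpha a_3,\ \alpha a_4\Big),\qquad
\Gamma(x,a)=\frac{G(x,\zeta(a))-G(x,\zeta_0)}\alpha.$$
In the coordinates $a$, the piece $\mathcal P$ lies in a ball of radius $O(1)$ about the origin.

We check that all derivatives of $\Gamma$ are $O(1)$, uniformly in $\alpha$, $\beta$ and $\mathcal P$, when $a=O(1)$ and $(x,\zeta(a))\in\mathcal N$. For such $a$ we have $u=O(\alpha)$ and $v=O(\beta)$.
\begin{itemize}
\item A derivative involving $a_3$ or $a_4$ carries a factor $\alpha$, which cancels the denominator.
\item When $u=0$ we have $G=(x^c+v)^{1/c}$, which does not depend on $\nu$. So $\partial_\nu G$ and all its derivatives in $(x,c,\nu)$ are $O(\alpha)$. This handles the remaining derivatives involving $a_2$.
\item When $u=v=0$ we have $G=x$. So $\partial_cG$ and all its derivatives in $(x,c)$ are $O(\beta)$. This handles the remaining derivatives involving $a_1$, since they carry a factor $\alpha/\beta$.
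\item Finally, $\Gamma$ and its derivatives in $x$ alone vanish at $a=0$. They are bounded by integrating along the segment from $0$ to $a$.
\end{itemize}

Next, $W_\Gamma=W_G/(\alpha\beta)$. On the $\frac14$-neighborhood of $\mathcal P$, taken in the coordinates $a$, we have $|u|\geq\alpha/4$ and $|u|+|v|\geq\beta/4$. There Lemma \ref{lem:curv} gives $|W_\Gamma|+|\partial_xW_\Gamma|\gg1$.

Multiply $b(x,\zeta(a))$ by a cutoff in $a$ with bounded derivatives, which equals $1$ on $\mathcal P$ and is supported in this neighborhood. Put
$$F(x,w)=\mathbf 1_U(x)\,\overline{f(x)}\,f\big(G(x,\zeta_0)+\alpha w\big),$$
which has frequency $R\alpha\geq1$ in $w$. Lemma \ref{lem:count} now applies with uniform constants, and gives
$$\sum_Q\sup_{Q\cap\mathcal P}|\mathcal K|^{20}\ll(R\alpha)^{1+\eps},$$
where $Q$ runs over cubes of side $1/(R\alpha)$ in the coordinates $a$.

Such a cube confines $c_1$ to an interval of length $1/(R\beta)$, and it confines $c_2-c_1$ to an interval of length $1/R$. Hence $\omega(Q)\ll(R\beta)^{-s}R^{-s}$. Summing over the pieces,
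$$\int_{\mathcal R}|\mathcal K|^{20}\,d\omega\ll\Big(\frac\beta\alpha\Big)^2(R\alpha)^{1+\eps}R^{-2s}\beta^{-s}\leq\alpha^{-1}R^{1-2s+\eps}.$$
Since $\omega(\mathcal R)\ll\alpha^s$, H\"older's inequality gives
$$\int_{\mathcal R}|\mathcal K|\,d\omega\ll\alpha^{(19s-1)/20}R^{(1-2s+\eps)/20}\leq R^{(1-2s+\eps)/20}.$$
Summing over the regions proves \eqref{eq:T}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:curv}]
We write $\Wr$ for the Wronskian. Multiplying $n$ functions by a common factor $m$ multiplies their Wronskian by $m^n$. A change of variable multiplies it by a power of the derivative of that change.

We use the parameters $(c_1,\nu_1,c_2,\nu_2)=(c,\nu,c+u,\nu+v)$, which does not alter $W_G$. Put $x_1=x$, $y=\gamma_{c_1,\nu_1}(x)$ and $x_2=G(x,\zeta)$, so that $x_i^{c_i}+y^{c_i}=\nu_i$ for $i=1,2$. Let
$$\Sigma_i=x_i^{c_i}\log x_i+y^{c_i}\log y.$$
Differentiating the two relations with $x$ fixed, we find
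$$\Big(\frac{x_2}y\Big)^{c_2-1}dG=\frac{y^{1-c_2}}{c_2}\,(d\nu_2-\Sigma_2\,dc_2)-\frac{y^{1-c_1}}{c_1}\,(d\nu_1-\Sigma_1\,dc_1).$$
Take $t=\log y$ as the variable. Up to a smooth nonvanishing factor, $W_G$ equals
\begin{equation}\label{eq:four}
\Wr\big(e^{-c_1t},\ e^{-c_2t},\ e^{-c_1t}\Sigma_1,\ e^{-c_2t}\Sigma_2\big).
\end{equation}

Let $z_i=(y/x_i)^{c_i}=e^{c_it}/(\nu_i-e^{c_it})$ and $L_i=\log z_i$. Then
$$\partial_t\Sigma_i=e^{c_it}L_i,\qquad\partial_tL_i=c_i(1+z_i).$$
So the operator $(\partial_t+c_1)(\partial_t+c_2)$ annihilates the first two functions in \eqref{eq:four}, and it sends the last two to
$$A_1=c_1(1+z_1)+c_2L_1,\qquad A_2=c_2(1+z_2)+c_1L_2.$$
By row operations, \eqref{eq:four} equals $-u\,e^{-(c_1+c_2)t}\Wr(A_1,A_2)$.

Since $A_1=A_2$ when $u=v=0$, we can write $A_2-A_1=uZ_1+vZ_2$ with smooth functions $Z_1,Z_2$ of $(t,\zeta)$. Therefore
$$W_G=u\,m\,(uD_1+vD_2),\qquad D_i=\Wr(A_1,Z_i),$$
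where $m$ is smooth and does not vanish.

It suffices to show that $\Wr(D_1,D_2)\neq0$ at the base point. For then the Wronskian of $mD_1$ and $mD_2$ with respect to $x$ is bounded away from zero on a small box. This means that the linear map sending $(u,v)$ to $(W_G/u,\ \partial_xW_G/u)$ has a uniformly bounded inverse, which is the assertion.

Set $u=v=0$ and drop the indices of $z$ and $L$. At fixed $t$ we have $\partial_cL=t(1+z)$ and $\partial_\nu L=-(1+z)/\nu$. Hence
$$A_1=c(1+z+L),\qquad Z_1=1+z-L+ct(1+z)^2,\qquad Z_2=-\frac c\nu(1+z)^2.$$
By Jacobi's identity for determinants,
$$\Wr(D_1,D_2)=A_1\Wr(A_1,Z_1,Z_2).$$
At the base point $L=c_*\log(y_*/x_*)$. The factor $A_1=c(1+e^L+L)$ vanishes only for $L=-L_0$, which is excluded.

For the second factor, note that $ct=\log\nu+\log\frac z{1+z}$. So the functions $A_1,Z_1,Z_2$, divided by $(1+z)^2$, are obtained by an invertible constant linear transformation from
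$$1,\qquad P=\frac2{1+z}+\log\frac z{1+z},\qquad Q=\frac{1+z+L}{(1+z)^2}.$$
Since $\partial_tz\neq0$, we may take $z$ as the variable. Then
$$P'=\frac{1-z}{z(1+z)^2},\qquad Q'=P'-\frac{2L}{(1+z)^3},\qquad\frac{Q'}{P'}=1+\frac L{\sinh L}.$$
For $L\neq0$, neither $P'$ nor the derivative of $L/\sinh L$ vanishes. Thus $\Wr(1,P,Q)=(P')^2(Q'/P')'\neq0$ at the base point.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}, in the following form (see \cite{GLYZ}). Let $j\geq1$ and $r=j(j+1)$, and let $D$ be a power of $2$. Let $F_1,\dots,F_D$ be Schwartz functions on $\R^j$, where the spectrum of $F_i$ lies within distance $O(D^{-j})$ of the arc
$$\{(\tau,\tau^2,\dots,\tau^j):\ (i-1)/D\leq\tau\leq i/D\}.$$
Then
\begin{equation}\label{eq:dec}
\Big\|\sum_iF_i\Big\|_r\ll_\eps D^\eps\Big(\sum_i\|F_i\|_r^2\Big)^{1/2}.
\end{equation}
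By Fubini's theorem and Minkowski's inequality, \eqref{eq:dec} also holds for functions on $\R^5$, if the images of their spectra under a surjective linear map $\R^5\to\R^j$ satisfy the hypothesis.

\medskip
\emph{A fifth parameter.} By a partition of unity with $O(1)$ terms, we may assume that $b$ is supported in a small ball about a point $(x^0,a^0)$ at which $|W_\Gamma|+|\partial_xW_\Gamma|\geq C_0^{-1}$. Replace $\Gamma$ by
$$\Gamma(x,a)+a_5(x-x^0)^n,\qquad n\in\{3,4\}.$$
The Wronskian of this five-parameter family at $(x^0,a^0)$ is $\pm24W_\Gamma$ if $n=4$, and it is $\pm6\partial_xW_\Gamma$ if $n=3$. We choose $n$ so that it is $\gg1$ in absolute value. We also multiply $b$ by a narrow bump function of $a_5$ that equals $1$ at $0$. The original $\Phi$ is then the restriction of the new one to $a_5=0$.

By the inverse function theorem we have reached the following situation. The function $b$ is supported in $I\times\frac12\mathcal O$, where $I$ is an interval of length $|I|\leq1$, $\mathcal O\subset\R^5$ is a ball, and both have size $\asymp1$. For each $x_0\in I$, the map
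\begin{equation}\label{eq:jet}
a\mapsto z=\big(\partial_x^i\Gamma(x_0,a)/i!\big)_{0\leq i\leq4}
\end{equation}
is a diffeomorphism of $\mathcal O$ onto its image. It and its inverse have bounded derivatives of every order.

It is enough to prove that
\begin{equation}\label{eq:L20}
\|\Phi\|_{L^{20}(\R^5)}^{20}\ll R^{-4+\eps}.
\end{equation}
Indeed, for a cube $Q\subset\R^5$ of side $1/R$, Morrey's inequality gives
$$\sup_Q|\Phi|^{20}\ll R^5\int_Q\big(|\Phi|^{20}+|R^{-1}\nabla\Phi|^{20}\big).$$
By Bernstein's inequality, each component of $R^{-1}\nabla\Phi$ is a sum of two functions of the same form as $\Phi$, up to constant factors. So the lemma follows from \eqref{eq:L20} on summing over $Q$.

\medskip
\emph{The scales.} Fix a large multiple $M$ of $12$. Let $D$ be the largest power of $2$ with $D^{M+1}\leq R$, so that $R\asymp D^{M+1}$. We may assume that $R$ is large.

A smooth partition of unity in frequency splits $F$ into $O(D^4)$ functions, each bounded by $O(1)$. For each of them, the spectra in the second variable lie in an interval $\{|\xi-\xi_0|\leq RD^{-4}\}$ with $|\xi_0|\asymp R$. At the cost of a factor $O(D^{80})$ in \eqref{eq:L20}, we assume that $F$ itself is of this kind. We normalize so that $|F|\leq1$ and $|b|\leq1$.

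Divide $I$ into $D^m$ equal intervals, called the intervals of generation $m$. For such an interval $J$ put
$$\Phi_J(a)=\frac1{|J|}\int_JF(x,\Gamma(x,a))\,b(x,a)\,dx,$$
and let $N_r(m)$ be the maximum of $\|\Phi_J\|_r^r$ over generation $m$. The functions $\Phi_J$ are bounded by $1$ and supported in $\mathcal O$. So $N_r(m)\ll1$, and $N_r(m)$ is non-increasing in $r$. For $1\leq m\leq M$ put
$$j_m=\min(4,\fl{M/m}),\qquad r_m=j_m(j_m+1).$$

\medskip
\emph{Claim:} for $6\leq m\leq M$ and every $\eps'>0$,
\begin{equation}\label{eq:iter}
N_{r_m}(m-1)\ll D^{-r_m/2+\eps'}N_{r_m}(m)+R^{-10}.
\end{equation}

Write $j=j_m$ and $r=r_m$. Let $J=[x_0,x_0+\ell]$ have generation $m-1$, so that $\ell=|I|D^{1-m}$. Then $\Phi_J$ is the average of the $\Phi_{J'}$ over the $D$ intervals $J'\subset J$ of generation $m$.

We pass to the coordinates $z$ of \eqref{eq:jet}, which changes the norms by bounded factors. By Taylor's formula,
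$$\Gamma(x_0+t,a)=z\cdot\mathbf t+t^5E(t,z),\qquad\mathbf t=(1,t,t^2,t^3,t^4),$$
where $E$ has bounded derivatives. Put $\rho=RD^{-mj}$. Since $mj\leq M$ and $5(m-1)\geq4m+1$, we have
\begin{equation}\label{eq:rho}
1+R\ell^5\leq2\rho/D.
\end{equation}
For $0\leq t\leq\ell$ define
$$\Psi_t(z,z')=F\big(x_0+t,\ z\cdot\mathbf t+t^5E(t,z')\big)\,b(x_0+t,z'),$$
where $b$ is written in the new coordinates and extended by zero. Thus $\Phi_{J'}(z)$ is the average of $\Psi_t(z,z)$ over $x_0+t\in J'$. By Bernstein's inequality and \eqref{eq:rho}, the derivatives of $\Psi_t$ of order $n$ in $z'$ are $O((\rho/D)^n)$.

Let $\varphi_0$ be a Schwartz function on $\R^5$ whose Fourier transform equals $1$ near the origin and is supported in the unit ball. Define $\widetilde\Phi_{J'}(z)$ to be the average over $x_0+t\in J'$ of
$$\int\Psi_t(z,z')\,\rho^5\varphi_0\big(\rho(z-z')\big)\,dz'.$$
The function $\varphi_0$ has integral $1$, and all its higher moments vanish. Taylor expansion in $z'$ about $z$ therefore gives $\widetilde\Phi_{J'}-\Phi_{J'}=O_n(D^{-n})$ for every $n$. For large $|z|$ we have $\Phi_{J'}(z)=0$ and $\widetilde\Phi_{J'}(z)=O_n(D^{-n}|z|^{-6})$, because $\rho\geq D$. Hence
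$$\|\widetilde\Phi_{J'}-\Phi_{J'}\|_r\ll R^{-10}.$$

For fixed $t$ and $z'$, the integrand defining $\widetilde\Phi_{J'}$ is a product of two functions of $z$. The first has spectrum in $\{\xi\mathbf t:|\xi-\xi_0|\leq RD^{-4}\}$, and the second in the ball $B(0,\rho)$. So $\widetilde\Phi_{J'}$ is a Schwartz function with spectrum in
$$\{\xi\mathbf t:\ |\xi-\xi_0|\leq RD^{-4},\ x_0+t\in J'\}+B(0,\rho).$$
Apply the linear map
$$(\eta_0,\dots,\eta_4)\mapsto\big(\xi_0^{-1}\ell^{-i}\eta_i\big)_{1\leq i\leq j}.$$
It sends this set to within distance $O(D^{-4}+\rho R^{-1}\ell^{-j})=O(D^{-j})$ of the arc of the moment curve over $(J'-x_0)/\ell$. By \eqref{eq:dec},
$$\Big\|\frac1D\sum_{J'}\widetilde\Phi_{J'}\Big\|_r\ll D^{-1/2+\eps'/r}\max_{J'}\|\widetilde\Phi_{J'}\|_r.$$
This proves the claim.

\medskip
We now iterate. The exponents $r_m$ are non-increasing, so $N_{r_m}(m)\leq N_{r_{m+1}}(m)$. Also $r_m=20$ for $m\leq6$, since $M$ is large, and
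$$\sum_{m=1}^M\frac{r_m}2=\sum_{m=1}^M\sum_{i=1}^{j_m}i=\sum_{i=1}^4i\cdot\frac Mi=4M.$$
The terms with $m\leq5$ contribute $50$ to this sum. Applying \eqref{eq:iter} for $m=6,\dots,M$, with $\eps'=1/M$, we obtain
$$N_{20}(5)\ll D^{-4M+51}+R^{-10}\ll R^{-4}D^{55}.$$
The function $\Phi$ is $|I|$ times an average of functions $\Phi_J$ of generation $5$. Restoring the factor $D^{80}$, we get
$$\|\Phi\|_{20}^{20}\ll R^{-4}D^{135}\leq R^{-4+135/M}.$$
Since $M$ is arbitrarily large, this is \eqref{eq:L20}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baker1} R. Baker, \emph{Some Diophantine equations and inequalities with primes}, Funct. Approx. Comment. Math. \textbf{64} (2021), 203--250.

\bibitem{Baker2} R. Baker, \emph{The exceptional set for integers of the form $[p_1^c]+[p_2^c]$}, arXiv:2111.09869.

\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sobolev improving for averages over curves in $\R^4$}, Adv. Math. \textbf{393} (2021).

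\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. \textbf{184} (2016), 633--682.

\bibitem{CGY} M. Chen, S. Guo and T. Yang, \emph{A multi-parameter cinematic curvature}, preprint, 2023.

\bibitem{Christ} M. Christ, \emph{On trilinear oscillatory integral inequalities and related topics}, preprint, 2020.

\bibitem{Desh} J.-M. Deshouillers, \emph{Un probl\`eme binaire en th\'eorie additive}, Acta Arith. \textbf{25} (1973/74), 393--403.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. \textbf{12} (2024).

\bibitem{GK} S. W. Graham and G. Kolesnik, \emph{Van der Corput's method of exponential sums}, Cambridge University Press, 1991.

\bibitem{GGL} L. Guo, V. Z. Guo and L. Lu, \emph{Additive problems on $\fl{p^c}$}, arXiv:2505.19833.

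\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021), 1983--1998.

\bibitem{Kon} S. V. Konyagin, \emph{An additive problem with fractional powers}, Math. Notes \textbf{73} (2003), 594--597.

\bibitem{KN} L. Kuipers and H. Niederreiter, \emph{Uniform distribution of sequences}, Wiley, 1974.

\bibitem{Kum} A. V. Kumchev, \emph{A binary additive equation involving fractional powers}, Int. J. Number Theory \textbf{5} (2009), 281--292.

\bibitem{KL} A. Kumchev and M. B. S. Laporta, \emph{On a binary Diophantine inequality involving prime powers}, Number theory for the millennium II, A K Peters, 2002.

\bibitem{Laporta1} M. B. S. Laporta, \emph{On a binary Diophantine inequality involving prime numbers}, Acta Math. Hungar. \textbf{83} (1999), 179--187.

\bibitem{Laporta2} M. B. S. Laporta, \emph{On a binary problem with prime numbers}, Math. Balkanica (N.S.) \textbf{13} (1999), 119--123.

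\bibitem{LLO} J. Lee, S. Lee and S. Oh, \emph{The elliptic maximal function}, preprint, 2023.

\bibitem{Mattila} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{PeS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. \textbf{102} (2000), 193--251.

\bibitem{PT} Z. Petrov and D. Tolev, \emph{On an equation involving fractional powers with one prime and one almost prime variables}, arXiv:1604.03885.

\bibitem{PiS} I. I. Piatetski-Shapiro, \emph{On a variant of the Waring--Goldbach problem}, Mat. Sb. \textbf{30} (1952), 105--120.

\bibitem{PrS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

\bibitem{Tolev} D. I. Tolev, \emph{On a Diophantine inequality involving prime numbers}, Acta Arith. \textbf{61} (1992), 289--306.

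\bibitem{Zahl} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.

\end{thebibliography}
\end{document}
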